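\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\hat{\mathbb E}}
\newcommand{\hP}{\hat{\mathbb P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\sr}{\mathsf r}
\newcommand{\sm}{\mathsf m}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{Wilson loops on the sphere via discrete loop equations on quadratic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

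\begin{abstract}
We consider the Yang--Mills measure on the two-dimensional sphere with structure group $U(N)$, $SO(N)$ or $Sp(N)$, as $N\to\infty$. We show that Wilson loops concentrate near the same master field for all three series. This settles the master field conjecture on the sphere for the orthogonal and symplectic groups. We then find the joint fluctuations of arbitrary Wilson loops for every total area $T$, including the Douglas--Kazakov point $T=\pi^2$. They are of order $1/N$ and Gaussian, except for $U(N)$ with $T>\pi^2$, where an independent discrete Gaussian term appears.

The proof combines Nekrasov's equation for the gas of highest weights, which lives on a quadratic lattice in the orthogonal and symplectic cases, with an exchange relation for the Brownian loop on the group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}
Let $\mathsf G_N$ be one of $U(N)$, $SO(N)$, $Sp(N)$, viewed as a group of $N\times N$ unitary matrices, so that $N$ is even in the last case. Let $p_t$ be its heat kernel, normalized as in Section \ref{S21}. Draw a connected graph on a sphere of area $T$. The \emph{Yang--Mills measure} attaches a matrix $g_e\in\mathsf G_N$ to each oriented edge, with $g_{e^{-1}}=g_e^{-1}$, according to the law
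\begin{equation}\label{YM}
\frac1{p_T(1)}\prod_{\text{faces }F}p_{|F|}(g_{\partial F})\prod_{\text{edges }e}dg_e .
\end{equation}
Here $|F|$ is the area of $F$, and $g_\ell$ is the product of the matrices along a path $\ell$. The basic observables are the \emph{Wilson loops} $W_N(\ell)=\tr g_\ell$, where $\tr=N^{-1}\Tr$.

\subsubsection{The master field}
Wilson loops on any surface are expected to converge, as $N\to\infty$, to a deterministic function of the loop called the \emph{master field}. The conjecture goes back to Singer \cite{Sin}, and it is stated for all classical groups by Dahlqvist and Lemoine \cite{DL}, who study surfaces of positive genus. On the plane it was proved in \cite{AS,L2}, and the fluctuations were found in \cite{LM1,Dah}.

The sphere behaves differently. Its character expansion is dominated by highest weights with entries of order $N$, and these undergo a phase transition at $T=\pi^2$, see \cite{DoK,LM2,LW}. For $U(N)$ the limit of Wilson loops was predicted in \cite{Bou,DaK} and established by Dahlqvist and Norris \cite{DN}; see also Hall \cite{Hall}. To our knowledge two questions have remained open. The first is the existence of the master field on the sphere for $SO(N)$ and $Sp(N)$. The second is the law of the fluctuations of general Wilson loops around it, for any of the three series. We answer both.

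\subsubsection{Log-gases on quadratic lattices}
The highest weights of $U(N)$ form a discrete log-gas on a linear lattice. Borodin, Gorin and Guionnet \cite{BGG} analyzed such gases with discrete loop equations, which originate in the work of Nekrasov \cite{Nek}. For $SO(N)$ and $Sp(N)$ the interaction is $\prod(x_i^2-x_j^2)^2$, so the lattice is quadratic. Dimitrov and Knizel \cite{DK} discovered that such gases also obey a Nekrasov equation, in which each particle comes with a mirror image, and that deforming this equation yields a central limit theorem. This is the idea we use. It suits our problem because the observable in Nekrasov's equation is also the one that computes simple Wilson loops.

The theorems of \cite{DK} do not apply here. They keep the particles away from the fixed points of the reflection and assume off-criticality, and both conditions fail for us. We therefore give a separate proof.

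\subsection{Main results}
Fix $T>0$ and a graph on the sphere. Unless stated otherwise, loops are drawn in this graph. They may have arbitrary self-intersections and may repeat edges.

\begin{thm}\label{T1}
For each loop $\ell$ there is a real number $\Phi(\ell)$, the same for $U(N)$, $SO(N)$ and $Sp(N)$, such that
$$\E W_N(\ell)\to\Phi(\ell)\qquad\text{and}\qquad \E|W_N(\ell)-\E W_N(\ell)|^r=O(N^{-r})\ \text{ for all }r\ge1 .$$
\end{thm}

\begin{rem}
Since $\Phi$ does not depend on the series, it is the master field of \cite{DN}. Corollary \ref{Cext} extends the convergence to $SU(N)$ and to all rectifiable loops.
\end{rem}

Let $\mathbf K,\mathbf E$ be the complete elliptic integrals of modulus $k$, and let $\mathbf K',\mathbf E'$ be those of modulus $\sqrt{1-k^2}$. For $T>\pi^2$ we define $k\in(0,1)$ and an integer valued random variable $\sm$ by
\begin{equation}\label{km}
T=8\mathbf E\mathbf K-4(1-k^2)\mathbf K^2,\qquad \mathbb P(\sm=j)\propto\exp\Big(-\frac{\pi\mathbf K'}{2\mathbf K}\,j^2\Big).
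\end{equation}
For $T\le\pi^2$ we put $\sm=0$.

\begin{thm}\label{T2}
There exist a centered complex Gaussian field $\mathcal G$, independent of $\sm$, and a real function $\Psi$, with $\mathcal G(\ell^{-1})=\overline{\mathcal G(\ell)}$ and $\Psi(\ell^{-1})=-\Psi(\ell)$, for which the following holds. The variables $N(W_N(\ell)-\E W_N(\ell))$ converge jointly, in law and with all moments, to
$$\mathcal G(\ell)+2\pi i\,\sm\,\Psi(\ell)\quad\text{for }U(N),\qquad\qquad \sqrt2\operatorname{Re}\mathcal G(\ell)\quad\text{for }SO(N)\text{ and }Sp(N).$$
If $T>\pi^2$ and $\ell$ is a simple loop enclosing a small positive area, then $\Psi(\ell)\ne0$, so the unitary limit is not Gaussian.
\end{thm}

\begin{rem}
For simple loops, $\Phi$, $\Psi$ and the covariance of $\mathcal G$ are the contour integrals (\ref{base}) and (\ref{baseC}). For other loops they are given by a finite recursion, see Section \ref{S63}. The law of $\sm$ is the one found by Liechty and Wang \cite{LW} for the total winding number of nonintersecting Brownian bridges on the circle.
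\end{rem}

\subsection*{Outline}
Section \ref{S2} introduces the Brownian loop and the gas of highest weights. Section \ref{S3} gives the law of large numbers for the gas. In Section \ref{S4} we derive Nekrasov's equation and use it to find the fluctuations of the gas. Section \ref{S5} treats simple loops. Section \ref{S6} passes to general loops and proves the main theorems.

\section{General setup}\label{S2}

\subsection{Definition of the system}\label{S21}
Put $\eta=0,1,-1$ for $U(N)$, $SO(N)$, $Sp(N)$ respectively, and let $\nu=1+\eta^2$ and $\hbar=1/N$. We give the Lie algebra the inner product $-\nu^{-1}N\Tr(\xi\xi')$, with an orthonormal basis $(\xi_a)$, and we let $p_t$ be the heat kernel of $\Delta/2$. For $g,g'\in\mathsf G_N$ one has the standard identities (cf. \cite{L2})
\begin{equation}\label{magic}
\begin{split}
\sum_a\tr(\xi_ag\,\xi_ag')&=-\tr g\,\tr g'+\eta\hbar\tr(g^{-1}g'),\\
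\sum_a\tr(\xi_ag)\tr(\xi_ag')&=-\hbar^2\big(\tr(gg')-\eta^2\tr(gg'^{-1})\big).
\end{split}
\end{equation}

Let $(h_t)_{0\le t\le T}$ be the Brownian loop on $\mathsf G_N$, that is, the Brownian bridge from $1$ to $1$. A \emph{letter} is a pair $(t,\epsilon)\in[0,T]\times\{\pm1\}$, and a \emph{word} is a finite sequence of letters. For $w=((t_1,\epsilon_1),\dots,(t_m,\epsilon_m))$ we set $|w|=m$ and
$$W(w)=\tr\big(h_{t_1}^{\epsilon_1}\cdots h_{t_m}^{\epsilon_m}\big).$$
The word $w^{-1}$ has the reversed order and opposite signs. We write $\kappa(w_1,\dots,w_r)$ for the joint cumulant of $W(w_1),\dots,W(w_r)$.

The fundamental group of a graph on the sphere is generated by lassos $l_1,l_2,\dots$, one around each face, with the single relation $l_1l_2\cdots=1$. Under (\ref{YM}) their holonomies are distributed as the increments $h_{s_{i-1}}^{-1}h_{s_i}$, where $s_i-s_{i-1}$ is the area of the $i$-th face \cite[Section 2.4]{L1}. Hence any family of Wilson loops has the law of a family $W(w_1),W(w_2),\dots$, with words independent of $N$. It suffices to prove Theorems \ref{T1} and \ref{T2} for words.

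Throughout, $N$ is large. Constants may depend on $T$ and on the number and lengths of the words, but not on $N$ or on the times in the words.

\subsection{The gas of highest weights}
We label an irreducible character by $x=\hbar(\lambda+\rho)\in\mathbb L^n$, where $\lambda$ is the highest weight and $\rho$ is the Weyl vector. The data are as follows.
$$
\begin{array}{l|cccc}
 & U(n)&SO(2n+1)&Sp(2n)&SO(2n)\\\hline
\mathbb L&\hbar(\mathbb Z+\frac{n+1}2)&\hbar(\mathbb Z+\frac12)&\hbar\mathbb Z&\hbar\mathbb Z\\
\sigma(y)&y&y^2&y^2&y^2\\
\varsigma&0&1&1&-1
\end{array}
$$
Put $\varsigma_+=\max(\varsigma,0)$. By Weyl's formula the dimension is proportional to
$$d(x)=\prod_{i<j}(\sigma(x_i)-\sigma(x_j))\prod_ix_i^{\varsigma_+},$$
and the eigenvalue of $-\Delta$ is $N|x|^2$ plus a constant. The terms in the character expansion of $p_T(1)$ are therefore proportional to
\begin{equation}\label{gas}
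\mathbb P_N(x)\propto d(x)^2e^{-TN|x|^2/2}.
\end{equation}
We only use Weyl invariant observables, so we regard $\mathbb P_N$ as a probability measure on all of $\mathbb L^n$. Points of $\mathbb L$ are called \emph{sites}.

Let $\bx$ be the multiset $\{x_i\}$ if $\eta=0$ and $\{\pm x_i\}$ otherwise. Only the site $0$ can be repeated in $\bx$, and at most twice. We write
$$X_f=\sum_{y\in\bx}f(y),\qquad\mu_N=\hbar\sum_{y\in\bx}\delta_y,\qquad G_N(z)=\int\frac{\mu_N(dy)}{z-y}.$$

\section{Law of large numbers}\label{S3}

\subsection{The equilibrium measure}
Let $\mathcal M$ be the set of compactly supported probability measures with density at most $1$. On $\mathcal M$ consider the strictly convex functional
$$\mathcal I(\mu')=\frac T2\int y^2\mu'(dy)-\iint\log|y-y'|\,\mu'(dy)\mu'(dy').$$
Its minimizer was found in \cite{DoK}, with proofs in \cite{LM2,LW}. We verify it in the form that we need.

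For $T\le\pi^2$ put
$$\beta=2/\sqrt T,\qquad J=[-\beta,\beta],\qquad\sr(z)=\sqrt{z^2-\beta^2},\qquad\Theta=T\sr/2.$$For $T>\pi^2$, equation (\ref{km}) has a solution $k$, because its right side tends to $\pi^2$ and $\infty$ at the ends of $(0,1)$. Put $\beta=4\mathbf K/T$, $\alpha=k\beta$, $c_0=\beta^2(1-\mathbf E/\mathbf K)$ and
$$J=\{\alpha\le|y|\le\beta\},\qquad\sr(z)=\sqrt{(z^2-\alpha^2)(z^2-\beta^2)},\qquad\Theta(z)=\frac T2\int_\beta^z\frac{s^2-c_0}{\sr(s)}\,ds.$$
In both cases $\sr$ is holomorphic off $J$ and positive on $(\beta,\infty)$, and $\Theta$ is holomorphic off $[-\beta,\beta]$.

\begin{lem}\label{Leq}
The function $G(z)=Tz/2-\Theta(z)$ is the Stieltjes transform of a symmetric measure $\mu$, which is the unique minimizer of $\mathcal I$ on $\mathcal M$. Moreover:
\begin{enumerate}
\item The function $\mathcal F(y)=\frac T2y^2-2\int\log|y-y'|\mu(dy')$ is constant on $J$ and strictly larger for $|y|>\beta$. If $T>\pi^2$, it is strictly smaller on $(-\alpha,\alpha)$, where $\mu$ has density $1$.
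\item The function $H=2\sinh\Theta/\sr$ is entire. It has no zeros on $J$, except for a double zero at $0$ when $T=\pi^2$.
\end{enumerate}
\end{lem}
\begin{proof}
For $T\le\pi^2$, $\mu$ is a semicircle law with maximal density $\sqrt T/\pi$, and all claims are immediate. Let $T>\pi^2$. The choice of $c_0$, Legendre's relation and (\ref{km}) give, respectively,
$$\int_0^\alpha\frac{s^2-c_0}{|\sr(s)|}ds=0,\qquad\frac T2\int_\alpha^\beta\frac{s^2-c_0}{|\sr(s)|}ds=\pi,\qquad\Theta'(z)=\frac T2+z^{-2}+O(z^{-4}).$$
In particular $0<c_0<\alpha^2$. It follows that $\Theta$ is odd and $G(z)\sim1/z$. On $[-\beta,\beta]$, the function $\pi^{-1}\operatorname{Im}\Theta(y+i0)$ is even, equals $1$ on $[0,\alpha]$, and decreases strictly to $0$ on $[\alpha,\beta]$. This is the density of $\mu$. The odd function $\mathcal F'=2\operatorname{Re}\Theta$ vanishes on $J$ and is positive on $(0,\alpha)$ and on $(\beta,\infty)$. This proves (1), which is the variational characterization of the minimizer. Uniqueness of $\mu$ also shows that $k$ is unique.

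The function $\Theta$ jumps by $2\pi i$ across $(-\alpha,\alpha)$, so $\sinh\Theta$ is holomorphic off $J$. In the interior of $J$, both $\sinh\Theta$ and $\sr$ have opposite nonzero boundary values. At the endpoints both vanish exactly like a square root, since $c_0\ne\alpha^2,\beta^2$. This proves (2).
\end{proof}

\subsection{Convergence of empirical measures}
Given $B>\beta+2$, let $\hP$ be $\mathbb P_N$ conditioned on $\max|x_i|\le B$, and put $\bar X_f=X_f-\hE X_f$.

\begin{prop}\label{Papr}
For a sufficiently large $B$, fixed from now on, the following hold.
\begin{enumerate}
\item[(a)] $\mathbb P_N(\max|x_i|\ge y)\le e^{-cNy^2}$ for all $y\ge B$.
\item[(b)] $\hP(\mu_N\notin\mathcal U)\le e^{-cN^2}$ for every weak neighborhood $\mathcal U$ of $\mu$, with $c=c(\mathcal U)>0$.
\item[(c)] For each $\delta>0$, outside an event of $\hP$-probability $e^{-c(\delta)N}$, we have $\max|x_i|\le\beta+\delta$. If $T>\pi^2$, outside such an event $\bx$ also contains all sites of $[-\alpha+\delta,\alpha-\delta]$, apart from $0$ for $Sp(N)$.
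\item[(d)] $\hE e^{\bar X_f}\le\exp(2B^2\|f'\|_\infty^2)$ for all real $f\in C^1[-B,B]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\hat\bx$ be the multiset formed by $x_2,\dots,x_n$. Given $\hat\bx$, the probability that $x_1=y$ is proportional to
$$q(y)=y^{2\varsigma_+}e^{-TNy^2/2}\prod_{s\in\hat\bx}(y-s)^2.$$
It is therefore at most $q(y)/q(y')$ for any admissible site $y'$.

(a) Choose a site $y'\in[1,3]$ outside $\hat\bx$. The spacing of the lattice gives $q(y')\ge e^{-CN}$. If $|y|=\max|x_i|\ge1$, then $q(y)\le(2|y|)^{2N+2}e^{-TNy^2/2}$. Now sum over $y$ and over the label of the extreme particle.

(b) For a site $y$ and small $\delta$, the lattice spacing gives
\begin{equation}\label{ui}
\hbar\sum_{s\in\bx,\ 0<|s-y|<\delta}\big|\log|s-y|\big|=O(\delta\log(1/\delta)).
\end{equation}
Suppose that $\mu_N\to\mu'$ along configurations in $[-B,B]$ with $d(x)\ne0$. Then $\mu'\in\mathcal M$, and by (\ref{ui}),
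$$\nu N^{-2}\log\big(d(x)^2e^{-TN|x|^2/2}\big)\to-\mathcal I(\mu').$$
Rounding the quantiles of $\mu$ shows that $\mu$ is such a limit. There are $e^{O(N\log N)}$ configurations, and the minimizer is unique, so (b) follows by compactness.

(c) By (b) we may assume that $\hat\bx$ has empirical measure close to $\mu$. Then (\ref{ui}) shows that $\hbar\log q(y)$ is uniformly close to $-\mathcal F(y)$ over all sites of $[-B,B]$ with $q(y)\ne0$. Also $J$ contains a site $y'$ with $q(y')\neq0$. By Lemma \ref{Leq}(1), $q(y)/q(y')\le e^{-cN}$ for $|y|>\beta+\delta$, which gives the first claim. For the second, suppose that an allowed site $y\in[-\alpha+\delta,\alpha-\delta]$ is empty. Some particle, say $x_1$, sits at a site $y'\in J$. Since $y\notin\hat\bx$, this has conditional probability at most $q(y')/q(y)\le e^{-cN}$. A union bound over $y$, $y'$ and the label finishes the proof.

(d) We use a classical property of orthogonal polynomial ensembles. Write $X_f=\sum_i\phi(x_i)$, where $\phi=f$ if $\eta=0$ and $\phi(y)=f(y)+f(-y)$ otherwise. Tilt $\hP$ by $e^{sX_f}$ with $s$ real. Let $\Pi$ be the orthogonal projection of $\ell^2(\mathbb L\cap[-B,B])$ onto the polynomials of degree less than $\nu n$ multiplied by $e^{-TNy^2/4+s\phi(y)/2}$. The operator $(1-\Pi)y\Pi$ has rank at most one, so
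$$\tfrac12\sum_{y,y'}(y-y')^2\Pi(y,y')^2=\|(1-\Pi)y\Pi\|_{HS}^2\le B^2.$$
The tilted measure is determinantal. Its kernel $\Pi'$ is $\Pi$ if $\eta=0$, and is one of the projections $\frac12(\Pi(y,y')\pm\Pi(y,-y'))$ otherwise. In the latter case $\phi$ is even. In both cases we obtain
$$\operatorname{Var}X_f=\tfrac12\sum_{y,y'}(\phi(y)-\phi(y'))^2\,\Pi'(y,y')^2\le B^2\|\phi'\|_\infty^2\le4B^2\|f'\|_\infty^2 .$$
This bounds the second derivative of $s\mapsto\log\hE e^{s\bar X_f}$, and (d) follows.
\end{proof}

\section{Nekrasov's equations}\label{S4}

\subsection{Formulation}
Let $\mathcal E$ be the set of nonzero weights of the defining representation. It consists of the basis vectors $e_i$ if $\eta=0$, and of the vectors $\pm e_i$ otherwise. For $e\in\mathcal E$ let $z_e=\langle e,x\rangle+\hbar/2$, and note that $N|x+\hbar e|^2-N|x|^2=2z_e$. Our observable is
$$\Y_x(z)=\Big(1+\frac{\varsigma\hbar}{2z}\Big)\prod_{i=1}^n\frac{\sigma(z+\hbar/2)-\sigma(x_i)}{\sigma(z-\hbar/2)-\sigma(x_i)}=\Big(1+\frac{\varsigma\hbar}{2z}\Big)\prod_{y\in\bx}\frac{z+\hbar/2-y}{z-\hbar/2-y}.$$
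Under $\hP$, uniformly in $|z|\ge B+1$, it satisfies
\begin{equation}\label{Yexp}
\Y_{\pm x}(\pm z)=\Big(1\pm\frac{\varsigma\hbar}{2z}\Big)\exp\big(\pm G_N(z)+O(\hbar^2)\big).
\end{equation}
The next identity is a form of the Perelomov--Popov formula \cite{PP}.

\begin{lem}
If $d(x)\ne0$, then
\begin{equation}\label{pf}
\Y_x(z)=1+\frac{\varsigma\hbar}{2z}+\hbar\sum_{e\in\mathcal E}\frac{d(x+\hbar e)}{d(x)}\cdot\frac1{z-z_e}.
\end{equation}
\end{lem}
\begin{proof}
By continuity we may take $x\in\mathbb R^n$ generic, so that all poles are simple. Both sides tend to $1$ at infinity. If $\eta\ne0$ the product equals $1$ at $z=0$, so the residues at $0$ agree. At $z_e$, with $e=\pm e_i$ and $y=\langle e,x\rangle$, the residue of $\Y_x$ is
$$\hbar\Big(\frac{y+\hbar}{y}\Big)^{\varsigma_+}\prod_{j\ne i}\frac{\sigma(y+\hbar)-\sigma(x_j)}{\sigma(y)-\sigma(x_j)}=\hbar\,\frac{d(x+\hbar e)}{d(x)}.\qedhere$$
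\end{proof}

The following is the analogue of \cite[Theorem 4.1.1]{DK} for our gas, deformed by $e^{X_f}$. Let $B_N$ be the largest site of $[-B,B]$ plus $\hbar/2$.

\begin{thm}[Nekrasov's equation]\label{Tnek}
Let $f$ be a polynomial, assumed even if $\eta\ne0$. Put $\delta f(z)=\nu\,(f(z+\hbar/2)-f(z-\hbar/2))$ and
$$R_N^f(z)=e^{-(Tz-\delta f(z))/2}\,\hE\big[e^{\bar X_f}\Y_x(z)\big]+e^{(Tz-\delta f(z))/2}\,\hE\big[e^{\bar X_f}\Y_{-x}(-z)\big].$$
Then $(z^2-B_N^2)R_N^f(z)$ is entire.
\end{thm}
\begin{proof}
Insert (\ref{pf}) in both terms. If $\eta\neq0$ then $\delta f(0)=0$, so the terms $\pm\varsigma\hbar/(2z)$ together produce no pole. Take a pair $(x,e)$ in the first expectation and put $x'=x+\hbar e$. Since $X_f(x')-X_f(x)=\delta f(z_e)$, this pair contributes at $z_e$ a residue equal to a fixed constant times
$$d(x)\,d(x')\exp\Big(-\frac{TN}4\big(|x|^2+|x'|^2\big)+\frac{X_f(x)+X_f(x')}2\Big).$$
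The pair $(x',e)$ in the second expectation contributes the opposite residue at the same point. A nonzero contribution is left unmatched only if one of $x,x'$ leaves $[-B,B]^n$, and then the pole is at $\pm B_N$.
\end{proof}

\subsection{Asymptotics of Nekrasov's equations}
For $u$ holomorphic off $J$ and $\phi$ holomorphic near $J$, write $\langle u,\phi\rangle=\frac1{2\pi i}\oint u\phi\,dz$, where the contour closely surrounds $J$. Define
$$\B_f(z)=-\frac1{2\sr(z)}\cdot\frac1{2\pi i}\oint\frac{\sr(y)f'(y)}{z-y}dy,\qquad\B(f,\phi)=\langle\B_f,\phi\rangle,$$
with $z$ outside the contour. For $T\le\pi^2$, the substitution $z=\frac\beta2(s+s^{-1})$ shows that the rescaled Chebyshev polynomials $C_j(\beta\cos\theta)=\cos j\theta$ satisfy
\begin{equation}\label{cheb}
\B(C_j,C_l)=\tfrac j4\,\delta_{jl}.
\end{equation}
In this case we put $\Q(f)=\B(f,f)$ and $\psi=0$.

For $T>\pi^2$ put $A=\pi\beta/\mathbf K'$ and $\omega=A/\sr$. Let $\chi$ be a smooth odd function equal to $1/2$ on $[\alpha/2,\infty)$. Then $\langle\omega,\chi\rangle=1$ and $\langle\omega,y\rangle=A$, where $y$ denotes the identity function. In this case we put
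$$\Q(f)=\B\big(f,f-\langle\omega,f\rangle\chi\big)+\frac{\langle\omega,f\rangle^2}{TA},\qquad\psi(f)=\frac{\langle\omega,f\rangle}{TA}.$$
We write $\Q(f,\phi)$ for the polarization of $\Q$, and $\check f(y)=f(-y)$.

\begin{thm}\label{Tgas}
Let $f$ be real analytic on $[-B,B]$. Then
$$\lim_{N\to\infty}\hE e^{\bar X_f}=\begin{cases}e^{\Q(f)/2}\,\E e^{2\pi i\sm\psi(f)}&\text{if }\eta=0,\\ e^{(\Q(f,f)+\Q(f,\check f))/2}&\text{if }\eta\ne0,\end{cases}$$
and all joint cumulants of such variables $\bar X_f$ converge accordingly.
\end{thm}
\begin{rem}
The use of a tilted loop equation goes back to Johansson \cite{Joh}. Discrete Gaussian corrections for general off-critical discrete ensembles are studied in \cite{BoGG}. The orthogonal polynomials behind (\ref{gas}) are analyzed in \cite{Lie,LW}, which together with \cite{BD} suggests another route to parts of Theorem \ref{Tgas}. For us the theorem is an intermediate step, needed for all $T$.
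\end{rem}

\begin{proof}
We divide the argument into five steps.

\step1 We first set up the limit. By Proposition \ref{Papr}(d), every subsequence has a further subsequence along which $(\bar X_f)_{f\in C^1}$ converges, with all exponential moments, to a linear family $\zeta(f)$ obeying the same bound. We must identify $L(f)=\E e^{\zeta(f)}$. By Proposition \ref{Papr}(c), $\zeta(f)=0$ when $f$ vanishes near $J$. Hence
$$u_f(z)=\E\Big[e^{\zeta(f)}\zeta\Big(\frac1{z-\cdot}\Big)\Big]$$
is holomorphic off $J$. It is $O(z^{-2})$ at infinity, because $\zeta(1)=0$. For $\phi$ holomorphic near $J$ we have
\begin{equation}\label{dL}
\partial_sL(f+s\phi)\big|_{s=0}=\langle u_f,\phi\rangle.
\end{equation}
If $\eta\ne0$ then $X_f$ depends only on the even part of $f$. In that case we take $f$ even, and we note that $u_f$ and $\B_f$ are odd.

\step2 In this step we solve the limiting Nekrasov equation. Let $f$ be a real polynomial. Write $G_N=\hE G_N+\hbar\bar X_{1/(z-\cdot)}$ and expand (\ref{Yexp}) to first order, using Proposition \ref{Papr}(b) and (d). Locally uniformly in $|z|\ge B+1$ we get
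$$N\big(R_N^f-\hE e^{\bar X_f}\cdot R_N^0\big)\longrightarrow-2\sinh\Theta\cdot\Big(u_f+\frac\nu2L(f)f'\Big).$$
By Theorem \ref{Tnek} and the maximum principle, the limit multiplied by $z^2-B^2$ extends to an entire function. The limit is holomorphic off $J$, in particular at $\pm B$, so it is itself entire. We divide it by $H$ and use that $\sr f'+2\sr\B_f$ is a polynomial. Lemma \ref{Leq}(2) then shows that $\sr\cdot(u_f-\nu L(f)\B_f)$ is entire, except for a possible double pole at $0$ when $T=\pi^2$. From the behavior at infinity,
\begin{equation}\label{sol}
u_f-\nu L(f)\B_f=\begin{cases}0&\text{if }T<\pi^2,\\ c_1/(z\sr)+c_2/(z^2\sr)&\text{if }T=\pi^2,\\ c_1\,\omega&\text{if }T>\pi^2,\end{cases}
\end{equation}
with constants depending on $f$.

We claim that $c_2=0$. The functional $\phi\mapsto\E[e^{\zeta(f)}\zeta(\phi)]$ is bounded by $C\|\phi'\|_\infty$. Thus $u_f(z)=\int(z-y)^{-2}\varpi(dy)$ for a finite measure $\varpi$. By dominated convergence, $z^2u_f(z)\to\varpi(\{0\})$ as $z\to0$ along either half of the imaginary axis. By (\ref{sol}) these two limits are $\pm c_2/(i\beta)$, which proves the claim.

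If $\eta\ne0$ then $c_1=0$ by parity. So for $\eta\ne0$, and for $T<\pi^2$, equation (\ref{dL}) integrates to $L(f)=e^{\nu\B(f,f)/2}$. By polynomial approximation and Proposition \ref{Papr}(d), this extends to real analytic $f$. In the same way, (\ref{sol}) for $T>\pi^2$ extends to all real $f$ that are holomorphic near $J$.

\step3 Let $\eta=0$ from now on. Here we record the effect of shifting all particles by $\hbar$. The shift multiplies the weight (\ref{gas}) by $e^{-TX_y-T/2}$, where $X_y=\sum x_i$ has mean zero. It changes $X_f$ by $\int f'd\mu_N+O(\hbar)$ for $f\in C^2$. The boundary sites are negligible by Proposition \ref{Papr}(c) and (d). Hence
\begin{equation}\label{shift}
L(f)=\exp\Big(-\frac T2+\int f'd\mu\Big)\,L(f-Ty).
\end{equation}

\step4 Suppose that $T=\pi^2$, and put $\omega_0=1/(z\sr)$. By (\ref{dL}) and (\ref{sol}), the quantity $L(f)e^{-\B(f,f)/2}$ does not change when we add to $f$ a polynomial $\phi$ with $\langle\omega_0,\phi\rangle=0$. So
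$$L(f)=e^{\B(f,f)/2}\Lambda(\langle\omega_0,f\rangle)$$
for some positive function $\Lambda$. We have $\langle\omega_0,y\rangle=1$ and $\B(y,y)=1/T$, so (\ref{shift}) with $f=sy$ gives $\Lambda(s)=\Lambda(s-T)$.

For odd $j$ one computes $\langle\omega_0,C_j\rangle=\pm1/\beta$. By (\ref{cheb}) and the divergence of $\sum_{j\text{ odd}}1/j$, there are real polynomials $\phi_l$ with $\langle\omega_0,\phi_l\rangle=1$ and $\B(\phi_l,\phi_l)\to0$. Then $\log\Lambda(s)=\lim_l\log L(s\phi_l)$ is convex. Being periodic, it is constant, and so $\Lambda\equiv1$.

\step5 Suppose that $T>\pi^2$. Let $s=\langle\omega,f\rangle$ and $\phi=f-s\chi$. Then $\langle\omega,\phi\rangle=0$ and $\B_\chi=0$, so (\ref{dL}) and (\ref{sol}) give
$$L(f)=e^{\B(f,\phi)/2}\Lambda(s),\qquad\Lambda(s)=\E e^{s\zeta(\chi)}.$$
By symmetry $\hE X_\chi=0$. On the event of Proposition \ref{Papr}(c), $X_\chi$ is half the difference between the numbers of positive and negative particles. This is an integer for either parity of $N$. Thus $\zeta(\chi)$ is a symmetric integer valued variable, with probabilities $P_j$, say.

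Since $\int\chi'd\mu=1$, equation (\ref{shift}) with $f=s\chi$ reads $\Lambda(s)=C_0e^s\Lambda(s-TA)$ for a constant $C_0>0$. This means that $P_{j+1}=C_0e^{-TAj}P_j$. Symmetry forces $C_0=e^{-TA/2}$, so $P_j\propto e^{-TAj^2/2}$. As $2\pi^2/(TA)=\pi\mathbf K'/(2\mathbf K)$, Poisson summation gives
$$\Lambda(s)=e^{s^2/(2TA)}\,\E e^{2\pi i\sm s/(TA)}.$$
This completes the case $\eta=0$.

Finally, reflection symmetry of the unitary gas gives $\Q(\check f)=\Q(f)$. For $\eta\neq0$ and $f_e=(f+\check f)/2$, the exponent found in Step 2 is therefore $\B(f_e,f_e)=\Q(f_e)=\frac12(\Q(f,f)+\Q(f,\check f))$.
\end{proof}

\section{Central limit theorem: Part I}\label{S5}
In this section we treat words with one letter, which correspond to simple loops. All integrals are over positively oriented circles of radius larger than $B+1$.

\subsection{A contour integral formula}
Let $S(z)=z^2/(z^2-\hbar^2)$. Given signs $\epsilon_i,\epsilon_j$, define
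$$S_{ij}=\begin{cases}S(z_i-z_j)&\text{if }\eta=0,\ \epsilon_i=\epsilon_j,\\ 1/S(z_i+z_j)&\text{if }\eta=0,\ \epsilon_i\ne\epsilon_j,\\ S(z_i-z_j)/S(z_i+z_j)&\text{if }\eta\ne0.\end{cases}$$
For $U(N)$, formulas of the following type appear in \cite{Bou,DaK,DN}.

\begin{prop}\label{Pcont}
For $0\le t_1\le\dots\le t_r\le T$ and fixed radii $|z_1|>\dots>|z_r|$,
$$\E\prod_{j=1}^r\Big(\tr h_{t_j}^{\epsilon_j}-\frac{\eta\hbar}2\Big)=\oint\!\cdots\!\oint\hE\Big[\prod_j\Y_{\epsilon_jx}(z_j)\Big]\prod_{i<j}S_{ij}\prod_j\frac{e^{-t_jz_j}dz_j}{2\pi i}+O(e^{-cN}).$$
\end{prop}
\begin{proof}
Expand the heat kernels of the bridge in characters, and use the rule for tensoring with the defining representation. This gives
$$\E\prod_j\tr h_{t_j}^{\epsilon_j}=\E_{\mathbb P_N}\big[\mathcal T_{t_r}^{\epsilon_r}\cdots\mathcal T_{t_1}^{\epsilon_1}1\big],$$
where, for Weyl invariant $F$,
$$\mathcal T_t^+F(x)=\hbar m_0F(x)+\hbar\sum_{e\in\mathcal E}\frac{d(x+\hbar e)}{d(x)}e^{-tz_e}F(x+\hbar e),$$
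and $\mathcal T_t^-$ is the conjugate of $\mathcal T_t^+$ by $x\mapsto-x$. Here $m_0$ is the multiplicity of the zero weight, which is $1$ for $SO(2n+1)$ and $0$ otherwise. Using the signed polynomial $d$ accounts for weights that are not dominant, by Brauer's formula. On dominant weights $\mathcal T_0^\pm$ is a Markov kernel. So Proposition \ref{Papr}(a) lets us replace $\mathbb P_N$ by $\hP$ at the cost $O(e^{-cN})$.

Take $F=\prod_{i<j}\Y_{\epsilon_ix}(z_i)$. The move $\epsilon_jx\mapsto\epsilon_jx+\hbar e$ multiplies $F$ by $\prod_{i<j}S_{ij}$, evaluated at the midpoint $z_j$ of the move. This product is holomorphic inside the $z_j$-circle, and it equals $1$ at $z_j=0$ if $\eta\ne0$. In all four cases $m_0-\varsigma/2=\eta/2$, so (\ref{pf}) gives
$$\Big(\mathcal T_{t_j}^{\epsilon_j}-\frac{\eta\hbar}2\Big)F=F\cdot\oint\Y_{\epsilon_jx}(z_j)\prod_{i<j}S_{ij}\,\frac{e^{-t_jz_j}dz_j}{2\pi i}.$$
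The proposition follows by induction on $j$.
\end{proof}

\subsection{Cumulants of simple loops}
Let $\phi_{t,\epsilon}(y)=\frac1{2\pi i}\oint e^{-tz+G(z)}(z-\epsilon y)^{-1}dz$, which is a real entire function. For a one-letter word define
\begin{equation}\label{base}
\Phi(t,\epsilon)=\oint e^{-tz+G(z)}\frac{dz}{2\pi i},\qquad\Psi(t,\epsilon)=\psi(\phi_{t,\epsilon}).
\end{equation}
For $T>\pi^2$ this means $\Psi(t,\epsilon)=\frac\epsilon T\oint e^{-tz+G(z)}\frac{dz}{2\pi i\,\sr(z)}=-\epsilon t/T+O(t^2)$. For $t\le t'$ and $|z|>|z'|$ put
\begin{equation}\label{baseC}
\C\big((t,\epsilon),(t',\epsilon')\big)=\Q(\phi_{t,\epsilon},\phi_{t',\epsilon'})+\oint\!\oint\frac{\epsilon\epsilon'\,e^{-tz+G(z)}e^{-t'z'+G(z')}}{(z-\epsilon\epsilon'z')^2}\frac{dz\,dz'}{(2\pi i)^2},
\end{equation}
and extend $\C$ symmetrically. Let $k_r$ be the $r$-th cumulant of $2\pi i\sm$.

\begin{prop}\label{Psimple}
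For one-letter words, $\kappa(w)\to\Phi(w)$. For $r\ge2$, the quantity $N^r\kappa(w_1,\dots,w_r)$ is bounded uniformly in the times, and it converges to
\begin{equation}\label{target}
\K_r(w_1,\dots,w_r)=\begin{cases}\mathbf 1_{r=2}\,\C(w_1,w_2)+k_r\prod_j\Psi(w_j)&\text{if }\eta=0,\\ \mathbf 1_{r=2}\,\big(\C(w_1,w_2)+\C(w_1,w_2^{-1})\big)&\text{if }\eta\ne0.\end{cases}
\end{equation}
\end{prop}
\begin{proof}
The first claim follows from Proposition \ref{Pcont} and (\ref{Yexp}), since $\mu$ is symmetric. For the second, order the times and put $Y_j=\Y_{\epsilon_jx}(z_j)$. In Proposition \ref{Pcont}, write $\hE\prod Y_j$ as a sum over set partitions of products of cumulants, and write $\prod S_{ij}$ as a sum over graphs of products of $S_{ij}-1$. The cumulant $\kappa(w_1,\dots,w_r)$ is then, up to $O(e^{-cN})$, the integral of the sum over those pairs of a partition and a graph that together connect $\{1,\dots,r\}$.

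By (\ref{Yexp}) and Proposition \ref{Papr},
$$N(Y_j-\hE Y_j)=e^{G(z_j)}\bar X_{1/(z_j-\epsilon_j\cdot)}+o(1)$$
in every $L^p$, uniformly on the contours. So a block of size $l\ge2$ is $O(\hbar^l)$, while an edge is $O(\hbar^2)$. Connectedness requires that the number of edges plus the sum of $l-1$ over the blocks be at least $r-1$. Hence every term is $O(\hbar^r)$. The only terms that can fail to be $O(\hbar^{r+1})$ are the single block of size $r$ without edges and, for $r=2$, two singletons joined by an edge.

After multiplication by $N^r$, the first term tends to the limiting joint cumulant of the variables $\bar X_{\phi_{t_j,\epsilon_j}}$, which Theorem \ref{Tgas} computes. The second tends to the double integral in (\ref{baseC}) if $\eta=0$, and to its sum over $\epsilon'=\pm1$ if $\eta\ne0$.
\end{proof}

\section{Central limit theorem: Part II}\label{S6}
We now reduce general words to one-letter words. The tool is a version of the Makeenko--Migdal equations \cite{L2,DGHK}, which were used to reduce the law of large numbers to simple loops in \cite{DN,Hall}. We derive it directly for words. In this form it applies to all cumulants and needs no topological input.

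\subsection{The exchange relation}
A \emph{gap} of a word is a position between two cyclically consecutive letters. Let $w$ begin with the letters $(t_1,\epsilon_1),(t_2,\epsilon_2)$, and let $\gamma_0$ be the gap between them. Cutting $w$ at $\gamma_0$ and at a gap $\gamma$ produces two words $w'_\gamma,w''_\gamma$, one of which is empty exactly when $\gamma=\gamma_0$. We write $\tilde w$ for $w$ read from $\gamma_0$, and $v^\gamma$ for a word $v$ read from its gap $\gamma$. Let $\bv=(v_2,\dots,v_r)$ be a possibly empty list of words.

\begin{lem}\label{Lex}
Suppose that all times lie in $(0,T)$, and that $t_1,t_2$ differ from each other and from the times of all other letters. Then
\begin{equation}\label{ex}
(\epsilon_1\partial_{t_1}-\epsilon_2\partial_{t_2})\,\kappa(w,\bv)=-b_{\gamma_0}\kappa(w,\bv)-\mathrm{Cut}+\eta\hbar\,\mathrm{Twist}-\hbar^2\,\mathrm{Join},
\end{equation}
where
\begin{align*}
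\mathrm{Cut}&=\sum_{\gamma\in w,\ \gamma\ne\gamma_0}b_\gamma\Big[\kappa(w'_\gamma,w''_\gamma,\bv)+\sum_{I\subset\{2,\dots,r\}}\kappa(w'_\gamma,\bv_I)\,\kappa(w''_\gamma,\bv_{I^c})\Big],\\
\mathrm{Twist}&=\sum_{\gamma\in w}b_\gamma\,\kappa\big((w'_\gamma)^{-1}w''_\gamma,\bv\big),\\
\mathrm{Join}&=\sum_{j=2}^r\sum_{\gamma\in v_j}b_\gamma\Big[\kappa\big(\tilde wv_j^\gamma,\bv\setminus v_j\big)-\eta^2\kappa\big(\tilde w(v_j^\gamma)^{-1},\bv\setminus v_j\big)\Big].
\end{align*}
The real numbers $b_\gamma$ are bounded and do not depend on the group. For $\gamma\in w$ they depend only on the signs and the order of the times in $w$. For $\gamma\in v_j$ they depend only on these data for $w$ and $v_j$, and they change sign when $v_j$ is replaced by $v_j^{-1}$.
\end{lem}
\begin{proof}
Give each letter $u$ its own matrix variable $g_u$, and let $F=W(w)\prod_jW(v_j)$, viewed as a function of these variables. Let $\mathsf L_u^a$ and $\mathsf R_u^a$ be the derivatives at $s=0$ along $e^{s\xi_a}g_u$ and $g_ue^{s\xi_a}$. For either choice $\mathsf D\in\{\mathsf L,\mathsf R\}$, the operator $\mathsf D^a$ commutes with the heat semigroup, and
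$$\Delta(fg)-f\Delta g=(\Delta f)g+2\sum_a(\mathsf D^af)(\mathsf D^ag).$$
Fix $\tau<T$ larger than all the times. Up to time $\tau$, the loop is a Brownian motion weighted by $p_{T-\tau}(h_\tau)/p_T(1)$. Write $\E F$ as an alternating product of heat semigroups and multiplications by matrix entries. Differentiate in $t_i$, $i=1,2$, and move $\mathsf D^a$ past the later factors by the Leibniz rule. We obtain
\begin{equation}\label{dt}
\partial_{t_i}\E F=\sum_a\E\Big[\Big(\tfrac12\mathsf D_i^a+\sum_{u:\,t_u>t_i}\mathsf D_u^a+(\mathsf D^a\log p_{T-\tau})(h_\tau)\Big)\mathsf D_i^aF\Big].
\end{equation}
As $p_{T-\tau}$ is central, $\mathsf D^a\log p_{T-\tau}$ does not depend on the choice of $\mathsf D$.

Let $I_\gamma^a$ denote the insertion of $\xi_a$ at the gap $\gamma$. Each of $\mathsf L^a_u$, $\mathsf R^a_u$ acts as $\epsilon_u$ times the insertion at one side of the letter $u$. So for each $i=1,2$ we can choose $\mathsf D$ such that $\epsilon_i\mathsf D_i^aF=I_{\gamma_0}^aF$. With these choices the terms containing $\log p_{T-\tau}$ cancel, and
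$$(\epsilon_1\partial_{t_1}-\epsilon_2\partial_{t_2})\E F=\sum_\gamma b_\gamma\sum_a\E\big[I_\gamma^aI_{\gamma_0}^aF\big].$$
The stated properties of $b_\gamma$ can be read off from (\ref{dt}). In particular, inverting $v_j$ flips every sign $\epsilon_u$ in it and exchanges the two sides of each letter.

Now apply (\ref{magic}). A gap $\gamma\in w$ replaces $W(w)$ by $-W(w'_\gamma)W(w''_\gamma)+\eta\hbar W((w'_\gamma)^{-1}w''_\gamma)$. A gap $\gamma\in v_j$ replaces $W(w)W(v_j)$ by $-\hbar^2\big(W(\tilde wv_j^\gamma)-\eta^2W(\tilde w(v_j^\gamma)^{-1})\big)$.

To pass to cumulants, tilt the expectation by $\prod_j(1+s_jW(v_j))$, where the $s_j$ are formal variables with $s_j^2=0$. The normalizing constant does not depend on $t_1,t_2$. Taking the coefficient of $s_2\cdots s_r$ gives (\ref{ex}). The bracket in $\mathrm{Cut}$ is the usual expansion of a cumulant whose first entry is a product.
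\end{proof}

\subsection{Self-improving estimates}
We can delete a letter with time $0$ or $T$ without changing $W$. We can also delete the first two letters of a word if they are mutually inverse. We perform such deletions whenever possible.

Suppose that $|w|\ge2$ afterwards. Let $w(s)$ be the word in which $(t_1,t_2)$ is replaced by $(t_1+\epsilon_1s,\,t_2-\epsilon_2s)$. Let $s_*\le T$ be the first $s$ at which one of these two times reaches $\{0,T\}$, and let $w_*$ be $w(s_*)$ with that letter deleted. Lemma \ref{Lex} applies to $w(s)$ for all but finitely many $s\in[0,s_*]$, and cumulants are continuous in the times. With $\vartheta(s)=\exp\int_0^sb_{\gamma_0}$, we conclude that
\begin{equation}\label{rec}
\kappa(w,\bv)=\vartheta(s_*)\,\kappa(w_*,\bv)+\int_0^{s_*}\vartheta(s)\big[\mathrm{Cut}-\eta\hbar\,\mathrm{Twist}+\hbar^2\,\mathrm{Join}\big]ds.
\end{equation}
Define the \emph{complexity} of a list of nonempty words as $\sum_j(|w_j|-1)$. The list $(w_*,\bv)$ and all lists in $\mathrm{Cut}$ have smaller complexity than $(w,\bv)$. A deletion either lowers the complexity or creates an empty word, for which $W=1$.

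\begin{prop}\label{Pbound}
For $r\ge2$ and any words, $\kappa(w_1,\dots,w_r)=O(N^{-r})$, uniformly in the times.
\end{prop}
\begin{proof}
We show by induction on $j\ge0$ that all cumulants of order $r\ge2$ are $O(N^{-\min(r,j)})$. For $j=0$ this holds because $|W|\le1$. Assume it for $j$. We prove it for $j+1$ by a second induction, on complexity.

Complexity zero is Proposition \ref{Psimple}. Otherwise, put a word with at least two letters first and apply (\ref{rec}). By the first induction, $\hbar\,\mathrm{Twist}$ and $\hbar^2\,\mathrm{Join}$ are $O(N^{-\min(r,j+1)})$; for $r=2$ the cumulants in $\mathrm{Join}$ are bounded expectations. By the second induction, so are $\kappa(w_*,\bv)$ and $\kappa(w'_\gamma,w''_\gamma,\bv)$. Each product in $\mathrm{Cut}$ has two factors whose orders add up to $r+1$. Either one factor has order $r$ and the other is a bounded expectation, or both have order at least $2$. In both cases the second induction gives the same bound.
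\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}\label{S63}
We proceed in four steps. All limits under the integral in (\ref{rec}) are justified by Proposition \ref{Pbound} and bounded convergence.

\step1 We first prove Theorem \ref{T1}. Take $r=1$ in (\ref{rec}). By induction on $|w|$, $\kappa(w)$ converges to the real number defined by $\Phi(\emptyset)=1$, by (\ref{base}), and by
$$\Phi(w)=\vartheta(s_*)\Phi(w_*)+\int_0^{s_*}\vartheta\sum_{\gamma\ne\gamma_0}b_\gamma\,\Phi(w'_\gamma)\Phi(w''_\gamma)\,ds.$$
This recursion does not involve $\eta$. Centered moments are sums of products of cumulants of order at least $2$, and $\overline{W(w)}=W(w^{-1})$. So Proposition \ref{Pbound} gives the moment bounds.

\step2 In this step we find the limits of the higher cumulants for $U(N)$. For a function $\Xi$ on words, put
\begin{align*}
\mathcal A[\Xi](w)&=\vartheta(s_*)\,\Xi(w_*)+\int_0^{s_*}\vartheta\sum_{\gamma\in w,\ \gamma\ne\gamma_0}b_\gamma\big(\Xi(w'_\gamma)\Phi(w''_\gamma)+\Phi(w'_\gamma)\Xi(w''_\gamma)\big)ds,\\
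\mathcal J_\eta(w,v)&=\int_0^{s_*}\vartheta\sum_{\gamma\in v}b_\gamma\big(\Phi(\tilde wv^\gamma)-\eta^2\Phi(\tilde w(v^\gamma)^{-1})\big)ds.
\end{align*}
Multiply (\ref{rec}) by $N^r$, where $r\ge2$. By Proposition \ref{Pbound} the following terms vanish in the limit: the twists, the cumulants of order $r+1$, the products of two cumulants of order at least $2$, and the joins when $r\ge3$. By induction on complexity, for each series the limits $\K_r=\lim N^r\kappa$ exist, and
\begin{equation}\label{lin}
\K_r(w,\bv)=\mathcal A[\K_r(\cdot,\bv)](w)+\mathbf 1_{r=2}\,\mathcal J_\eta(w,v_2).
\end{equation}

Extend $\Psi$ from (\ref{base}) to all words by $\Psi(\emptyset)=0$ and $\Psi=\mathcal A[\Psi]$. Let $\eta=0$. For $r\ge3$, equation (\ref{lin}), Proposition \ref{Psimple} and the symmetry of $\K_r$ give $\K_r=k_r\prod_j\Psi(w_j)$, by induction on complexity. For $r=2$ define the symmetric function $\C=\K_2-k_2\Psi\otimes\Psi$. It agrees with (\ref{baseC}) on one-letter words, and
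\begin{equation}\label{Crec}
\C(w,v)=\mathcal A[\C(\cdot,v)](w)+\mathcal J_0(w,v).
\end{equation}
Thus the first line of (\ref{target}) holds for all words.

\step3 We now construct $\mathcal G$. Entrywise complex conjugation preserves the Brownian loop on $U(N)$. Hence $\K_r$ is real and does not change when all words are inverted.

We claim that $\Psi(w^{-1})=-\Psi(w)$. For $T\le\pi^2$ we have $\Psi=0$. For $T>\pi^2$, the variable $\sm$ is symmetric and not Gaussian, so $k_r\ne0$ for some even $r\ge4$. Take a one-letter word $v$ with $\Psi(v)=-\Psi(v^{-1})\ne0$. The claim follows from $\K_r(w^{-1},v^{-1},\dots,v^{-1})=\K_r(w,v,\dots,v)$. As a consequence,
\begin{equation}\label{Csym}
\C(w^{-1},v^{-1})=\C(w,v).
\end{equation}

Consider a finite sum $Z_N=\sum_wc_wN(W(w)-\E W(w))$ with $c_{w^{-1}}=\overline{c_w}$, which is a real random variable. The numbers $V=\sum c_wc_v\C(w,v)$ and $a=i\sum c_w\Psi(w)$ are real. By Step 2, the moments of $Z_N$ converge to the derivatives at zero of the entire function $e^{Vs^2/2}\,\E e^{2\pi as\sm}$. So $Z_N$ converges in law, and the limit has characteristic function
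$$e^{-Vs^2/2}\,\E e^{2\pi ias\sm}.$$
Choose $s\neq0$ with $as\in\mathbb Z$. A characteristic function is bounded by $1$, so $V\ge0$. Therefore there is a centered Gaussian field $\mathcal G$ with $\mathcal G(w^{-1})=\overline{\mathcal G(w)}$ and $\E\,\mathcal G(w)\mathcal G(v)=\C(w,v)$. The Cram\'er--Wold theorem now gives Theorem \ref{T2} for $U(N)$. Its last assertion follows from the expansion after (\ref{base}).

\step4 Finally, let $\eta\ne0$. For $r\ge3$, (\ref{lin}) and Proposition \ref{Psimple} give $\K_r=0$. The sign property of $b_\gamma$ in Lemma \ref{Lex} shows that
$$\mathcal J_\eta(w,v)=\mathcal J_0(w,v)+\mathcal J_0(w,v^{-1}).$$
By (\ref{Crec}), the function $\C(w,v)+\C(w,v^{-1})$ therefore satisfies the same recursion (\ref{lin}) as $\K_2$. It is symmetric by (\ref{Csym}), and it agrees with $\K_2$ on one-letter words. So the two functions are equal. By (\ref{Csym}) this is the covariance of $\sqrt2\operatorname{Re}\mathcal G$, which completes the proof.\qed

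\subsection{Two extensions}
For rectifiable loops, equip the sphere with a Riemannian metric of area $T$. Holonomies along such loops are defined by continuous extension from piecewise geodesic loops \cite[Chapter 3]{L1}.

\begin{cor}\label{Cext}
Theorem \ref{T1} also holds for $SU(N)$, with the same $\Phi$. For every rectifiable loop $\ell$, $W_N(\ell)$ converges in $L^2$ to a constant, which is the same for all four series.
\end{cor}
\begin{proof}
Brownian motion on $U(N)$ is the product of a Brownian motion on $SU(N)$ and $e^{i\hbar\theta_t}$, where $\theta$ is an independent standard real Brownian motion. The unitary loop is thus a mixture over the events $\theta_T=2\pi j$, $j\in\mathbb Z$, with weights proportional to $e^{-2\pi^2j^2/T}p_T^{SU}(e^{-2\pi ij/N})$. Since $p_T^{SU}$ is maximal at $1$, the event $j=0$ has probability bounded below uniformly in $N$. On this event the loop is the $SU(N)$ loop multiplied by $e^{i\hbar\theta_t}$, with $\theta$ an independent Brownian bridge. The first claim follows from Theorem \ref{T1}.

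For the second claim we argue as in \cite{L2,DN}, using \cite[Theorem 3.3.1]{L1}. That theorem concerns a multiplicative function $\mathsf H$ from piecewise geodesic paths to a complete group with a bi-invariant metric. If $\operatorname{dist}(1,\mathsf H(l))\le C\sqrt t$ for all short simple loops $l$ enclosing area $t$, then $\mathsf H$ extends continuously to all rectifiable paths.

We apply it to the sequence of holonomies indexed by $N$, with the metric $\sup_N(\E\tr|g_N-g_N'|^2)^{1/2}$. The hypothesis holds, because Proposition \ref{Papr}(a) gives
$$\E\tr h_t=\E_{\mathbb P_N}\mathcal T_t^+1\ge1-t\,\E_{\mathbb P_N}(\max|x_i|+1)\ge1-Ct.$$
For $SU(N)$ it follows from the comparison above. Hence $W_N(\ell)$ is approximated in $L^2$, uniformly in $N$, by Wilson loops of piecewise geodesic loops. Theorem \ref{T1} applies to these.
\end{proof}

\end{document}
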